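\documentclass[12pt]{amsart}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Pa}{\mathcal{P}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corr}{Corollary}

\title{Twisted group factors and negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

This paper is about rescaling the von Neumann algebra of a rigid group. The fundamental group of a II$_1$ factor records which of its amplifications are isomorphic to it. Property (T) forces this group to be countable \cite{Con}, and negative curvature is a standard tool for proving that it is trivial. We show that the two together do not make it trivial once the group algebra is twisted by a scalar cocycle.

The main result is that every positive rational number lies in the fundamental group of a twisted group factor of some acylindrically hyperbolic group with property (T) and infinite conjugacy classes. A twist by signs already gives such a factor $M$ with $M\cong M_{64}(M)$. We also construct two word hyperbolic groups, with property (T) and infinite conjugacy classes, such that a twisted factor of one is a proper amplification of a twisted factor of the other.

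The first property (T) factors with nontrivial fundamental group were found recently by Suzuki \cite{Suz}. His rescaling takes place in an infinite abelian normal subgroup, which an acylindrically hyperbolic group cannot have. To our knowledge, it was open whether negative curvature rules out rescaling for twisted factors of Kazhdan groups. We do not settle the untwisted problem, Popa's conjecture that the ordinary group factor of a Kazhdan group has trivial fundamental group. The cocycle is essential to our argument.

The method is to make each defining relation commute with a matrix algebra, and to let that algebra move from one relation to the next. An elementary lemma on orthogonal projections shows that the resulting isomorphism preserves the trace.

We first construct the isomorphism and prove property (T). Then we make the groups act on CAT$(-1)$ complexes, which gives the hyperbolic examples. Finally, we treat the acylindrically hyperbolic examples and their fundamental groups.

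\section{Twisted Group Factors}

Let $c$ be a normalized $2$-cocycle on a countable group $G$, with values in the unit circle. The {\em twisted group algebra} $\C[G,c]$ has a basis of unitaries $u_g$, with $u_gu_h=c(g,h)u_{gh}$. Its trace $\tau$ takes the coefficient of $u_1$, and we use the inner product that $\tau$ defines. For a subgroup $S$, the span of the $u_g$ with $g\in S$ is written $\C[S]$. The von Neumann algebra generated in the GNS representation is $L(G,c)$. A trace preserving $*$-isomorphism of twisted group algebras extends to these completions.

If $G$ is infinite and {\em icc}, meaning that its nontrivial conjugacy classes are infinite, then $L(G,c)$ is a II$_1$ factor. It has property (T) when $G$ does, by the argument of Connes and Jones \cite{CJ}. The {\em fundamental group} of a II$_1$ factor $M$ is
\[ \mathcal{F}(M)=\{t>0 : M^t\cong M\}, \]
where the amplification $M^t$ is $M_t(\C)\otimes M$ when $t$ is an integer.

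Popa \cite{Pop} conjectured that, for an icc Kazhdan group $G$, an isomorphism $L(G)\cong L(G')^t$ forces $t=1$ and $G\cong G'$. The second assertion, Connes' rigidity conjecture, was disproved by OpenAI and by Zhou (see \cite{Zhou}). Kazhdan group factors with trivial fundamental group were obtained by Chifan, Das, Houdayer and Khan \cite{CDHK} and by Chifan, Ioana, Osin and Sun \cite{CIOS}. Rigidity in the presence of cocycles was developed in \cite{DV} and \cite{CFOT}. For icc groups commensurable with Kazhdan lattices in characteristic zero, $t=1$ is forced for all scalar twists and all icc groups $G'$ \cite{OAI}. This covers the icc cocompact lattices in $Sp(n,1)$, $n\geq 2$, which are hyperbolic. Theorem 3 shows that it does not extend to all hyperbolic Kazhdan groups.

A loxodromic element $u$ of a group acting on a hyperbolic space with base point $o$ is {\em WPD} if, for each $r$, there is an $n$ such that only finitely many group elements move both $o$ and $u^no$ by at most $r$. A group that is not virtually cyclic and has such an element is {\em acylindrically hyperbolic} \cite[Theorem 1.2]{Osin}.

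\section{The Pauli Algebra}

Fix a prime $p$, a primitive $p$-th root of unity $\zeta$, and an integer $d\geq 6$. Let $R=\mathbb{Z}\langle x,y,z\rangle$ be the free ring. By the commutator relations among elementary matrices, $EL_d(R)$ is generated by the set $\Sigma$ consisting of $1$, all $e_{ab}(1)$, $e_{ab}(x)$, $e_{ab}(y)$, and the single element $\sigma_0=e_{14}(z)$. Letting it act on columns and on rows, we form the group
\[ (R^d\oplus R^d)\rtimes EL_d(R). \]
This group has property (T), by the theorems of Ershov and Jaikin-Zapirain \cite{EJ} and Kassabov \cite{Kas}; see \cite[Proposition 2.4]{Suz}.

We use two $R$-modules $C=A\oplus B$ and $C'=A\oplus B'$, with bases over $\F_p$, and a linear map $s:C'\rightarrow C$. There are two choices.

\medskip

{\em The finite case.} The spaces $A=\F_p$, $B$, $B'$ have bases $\{a_0\}$, $\{b_1,b_2\}$, $\{b_1\}$. On each module, $x$ and $y$ act as the projection onto $A$, and $z$ permutes the basis cyclically. The map $s$ is the inclusion.

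\medskip

{\em The infinite case.} Here $A=\F_p[t,t^{-1}]$ and $B=B'=\F_p[t]$, with their monomial bases, and
\[ x(a,b)=(ta,0),\quad y(a,b)=(t^{-1}a,0),\quad z(a,b)=(b,a_+), \]
where $a_+$ is the polynomial part of $a$. The map $s$ is multiplication by $t$.

\medskip

The infinite case is a variant of the module in \cite{Suz}. There the shift commutes with the ring, while here $sz-zs$ has finitely many nonzero entries. In both cases $s$ commutes with $x$ and $y$, and maps the basis of $C'$ onto the basis of $C$ less one vector of $B$.

Let $W=C^d$ and $W'=(C')^d$, and let $\Gamma$ be the image of $EL_d(R)$ in $GL(W)\times GL(W')$. From now on $\Sigma$ denotes its image in $\Gamma$. The elements of $\Gamma$ have finitely many nonzero entries in each row and column, so they act on the span $W^\vee$ of the coordinate functionals. Put
\[ P=W\oplus W^\vee,\qquad \Lambda=P\rtimes\Gamma. \]
Let $D\subset P$ be spanned by the basis vectors of $B^d$ and their coordinate functionals. Define $T\subset P$ likewise from the first and fourth copies of $A$. Then $\sigma_0$ preserves $D+T$, and the other elements of $\Sigma$ preserve $D$.

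Objects built in the same way from $W'$ carry a prime. In the infinite case they coincide with the unprimed ones. Statements about one group alone will hold for its primed version with the same proof.

For a unit $a$ of the ring $A$, consider
\[ \begin{pmatrix}1&0&0\\ a&1&0\\ a^2&0&1\end{pmatrix}
\begin{pmatrix}1&-a^{-1}&-a^{-2}\\ 0&1&0\\ 0&0&1\end{pmatrix}. \]
Let $m(a)\in\Gamma$ act by this matrix on each of the first two triples of coordinates of $A^d$, and trivially on all remaining coordinates of $W$ and $W'$. It centralizes $D$, and distinct units give distinct elements.

\begin{lemma}
For three distinct units $a$, the subspaces $m(a)T$ are linearly independent modulo $D$. Moreover, finitely many $\Gamma$-conjugates of $D$ have trivial intersection.
\end{lemma}

\proof Identify the functionals in $W^\vee$ that vanish on $B^d$ with rows in $A^d$, by taking the constant term of the product. The matrix above has first column $(1,a,a^2)$, and its inverse has first row $(-1,a^{-1},a^{-2})$. Since $A$ is a domain, the first claim follows from the Vandermonde determinant.

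If $0\neq b\in B$, then $zb$ or $z^2b$ lies outside $B$. If a nonzero functional $\varphi$ vanishes on $A$, then $\varphi z$ or $\varphi z^2$ does not. Hence $D$ and its conjugates by the elements $e_{ab}(z)$ and $e_{ab}(z^2)$ intersect trivially. \qed

\medskip

For $w\in W$, $\varphi\in W^\vee$ and $\gamma\in GL(W)$, define operators on $\ell^2(W)$ by
\[ X_w\delta_v=\delta_{v+w},\qquad Z_\varphi\delta_v=\zeta^{\varphi(v)}\delta_v,\qquad \pi(\gamma)\delta_v=\delta_{\gamma v}. \]
The products $X_wZ_\varphi$ form a basis of the {\em Pauli algebra} $\Pa$. It is the algebraic tensor product of copies of $M_p(\C)$, one for each basis vector of $W$. Write $\Pa_\Phi$ for the product over a set $\Phi$ of basis vectors. The group $\Gamma$ acts on $\Pa$ by conjugation through $\pi$. The algebraic crossed product, with basis $X_wZ_\varphi u_g$, is $\C[\Lambda,c]$ for a cocycle $c$ whose values are powers of $\zeta$.

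Let $F$ be the set of the $d$ basis vectors missed by $s:W'\rightarrow W$, and put $Q=\Pa_F\cong M_{p^d}(\C)$. Note that $Q\subset\C[D]$. The next lemma uses the index of a shift, as in \cite{Suz} and in the theory of quantum cellular automata \cite{GNVW}.

\begin{lemma}
There is a trace preserving $*$-isomorphism
\[ \Theta:Q\otimes\C[\Lambda',c']\rightarrow\C[\Lambda,c],\qquad \Theta(q\otimes f)=q\,\theta(f), \]
with the following properties.
\begin{enumerate}
\item[(a)] $\Theta(Q\otimes\Pa'_\Phi)=\Pa_{s\Phi\cup F}$ for every $\Phi$. In particular, $\Theta$ maps $Q\otimes\C[D']$ onto $\C[D]$, and $Q\otimes\C[D'+T']$ onto $\C[D+T]$.
\item[(b)] For $g\in\Gamma$, one has $\theta(u_g)=\kappa(g)u_g$ with $\kappa(g)$ a unitary in $\Pa$. Here $\kappa(m(a))=1$, $\kappa(\sigma_0)\in\C[D+T]$, and $\kappa(\sigma)\in\C[D]$ for the other $\sigma\in\Sigma$.
\end{enumerate}
\end{lemma}

\proof For $g\in\Gamma$, let $\hat g$ act as $sgs^{-1}$ on $sW'$ and as the identity on the span of $F$. Put $\partial(g)=\hat gg^{-1}\in GL(W)$. Since $g\mapsto\hat g$ is a homomorphism,
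\[ \partial(gh)=\partial(g)\cdot g\partial(h)g^{-1}. \]
We have $\partial(m(a))=1$. For $\sigma\neq\sigma_0$ in $\Sigma$, the entries of $\partial(\sigma)-1$ lie in $F\times F$. The matrix $\partial(\sigma_0)-1$ has finitely many nonzero entries, all in the first and fourth copies of $C$. By the displayed identity, $\partial(g)-1$ has finitely many nonzero entries for every $g$. If they lie in $\Phi\times\Phi$ with $\Phi$ finite, then $\kappa(g)=\pi(\partial(g))$ belongs to $\Pa_\Phi$.

The same identity shows that $\theta(u_g)=\kappa(g)u_g$ is multiplicative in $g$. On $\Pa'$, let $\theta$ relabel the tensor factors by $s$. Conjugation by $\theta(u_g)$ acts on $\Pa$ as conjugation by $\pi(\hat g)$. It therefore fixes $Q$ and induces the action of $g$ on $\Pa'$. So $\Theta$ is a $*$-homomorphism satisfying (a) and (b).

It sends $(Q\otimes\Pa')u_g$ bijectively onto $\Pa u_g$ for each $g$, and it preserves the trace on $Q\otimes\Pa'$. Hence it is a trace preserving isomorphism. \qed

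\section{The Isomorphism}

In this section we enlarge $\Lambda$ and $\Lambda'$ so that $P$ and $P'$ cease to be normal, and we extend $\Theta$ to the larger groups. The relations will be matched one at a time, by unitaries that vary with the relation. A similar device underlies quantum isomorphisms of graphs \cite{AMR}.

Let $N$ be a large integer. It will be fixed in the next section and depends only on $d$. Assume that $A$ has more than $(|\Sigma|^2+1)N$ units. This always holds in the infinite case, and it holds for all large $p$ in the finite case.

Put $I=\{1,\dots,N\}\times\Sigma$. Choose distinct units $a_1,\dots,a_N$. Then choose distinct units $\bar a_1,\dots,\bar a_N$ successively so that the elements
\[ g_i=m(a_k)\,\sigma\, m(\bar a_k)^{-1},\qquad i=(k,\sigma)\in I, \]
are all distinct. At most $(|\Sigma|^2+1)N$ values are excluded at each step. Define
\[ S_i=D+m(a_k)T \ \mbox{ if } \sigma=\sigma_0,\qquad S_i=D \ \mbox{ otherwise}. \]
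Then $g_i^{-1}S_ig_i$ is $D+m(\bar a_k)T$ or $D$, respectively.

Choose a prime $\ell>|I|$ and vectors $v_i\in\F_\ell^5$, $i\in I$, any five of which are independent, for instance points of the moment curve. Let $H=\F_\ell^5\times\bigwedge^2\F_\ell^5$, with the product
\[ (v,\omega)(v',\omega')=(v+v',\ \omega+\omega'+\tfrac12 v\wedge v'). \]
The elements $h_i=(v_i,0)$ have order $\ell$, and any five of them generate $H$.

Take two copies $H^+$ and $H^-$ of $H$. Define $G$ as the quotient of $\Lambda*H^+*H^-$ by the relations
\[ [D,H^{\pm}]=1,\qquad [S_i,h_i^+]=1,\qquad g_ih_i^-g_i^{-1}=h_i^+\qquad (i\in I). \]
Killing $H^\pm$ retracts $G$ onto $\Lambda$, and we pull $c$ back along this retraction. Define $G'$ and $c'$ in the same way, with the same $g_i$ and $H$.

\begin{theorem}
There is a trace preserving $*$-isomorphism
\[ M_{p^d}(\C)\otimes\C[G',c']\cong\C[G,c]. \]
Consequently $L(G,c)\cong L(G',c')^{p^d}$.
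\end{theorem}

\proof Put $K=H^+*H^-$ and $G_0=\Lambda*_D(D\times K)$. The algebra $\C[G_0,c]$ is generated by $\C[\Lambda,c]$ and $\C K$, subject only to the condition that $K$ commutes with $\C[D]$. By Lemma 2(a), the rule $1\otimes k\leftrightarrow k$, for $k\in K$, extends both $\Theta$ and its inverse. We obtain a $*$-isomorphism
\[ \Theta:Q\otimes\C[G_0',c']\rightarrow\C[G_0,c]. \]

The algebra $\C[G'_0,c']$ is spanned by $\C[\Lambda',c']$ and the words
\[ f_0k_1f_1\cdots k_rf_r,\qquad r\geq1,\quad 1\neq k_j\in K,\quad f_j\in\C[\Lambda',c'], \]
in which $f_1,\dots,f_{r-1}$ are orthogonal to $\C[D']$. These words have trace zero, by the normal form in an amalgam. If $f\perp\C[D']$, then $\theta(f)\perp\C[D]$ by Lemma 2. Thus $\Theta$ sends $q$ tensored with such a word to a word of the same kind, and so it preserves the trace.

The kernel $J$ of $\C[G_0,c]\rightarrow\C[G,c]$ is the ideal generated by
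\[ fh_i^+-h_i^+f\quad (f\in\C[S_i]),\qquad r_i=u_{g_i}h_i^--h_i^+u_{g_i}. \]
By Lemma 2, after conjugating by $\theta(u_{m(a_k)})=u_{m(a_k)}$, we have
\[ \Theta(Q\otimes\C[S_i'])=\C[S_i],\qquad \kappa(g_i)\in\C[S_i]. \]
So $\Theta$ matches the ideals generated by the elements of the first kind. Modulo those elements,
\[ \theta(r'_i)=\kappa(g_i)u_{g_i}h_i^--h_i^+\kappa(g_i)u_{g_i}\equiv\kappa(g_i)\,r_i. \]
Since $\kappa(g_i)$ is invertible, $\Theta(Q\otimes J')=J$. Hence $\Theta$ descends to an isomorphism of the quotients. To compare their traces we need the following lemma.

\begin{lemma}
Let $G_0\rightarrow G$ be any surjection of groups, let $c$ be a cocycle pulled back from $G$, and let $J$ be the kernel of $\C[G_0,c]\rightarrow\C[G,c]$. Let $\mathcal{V}$ be the span of finitely many $u_w$, including $1$, and let $\xi$ be the orthogonal projection of $1$ onto $\mathcal{V}\ominus(J\cap\mathcal{V})$. Then the image in $\C[G,c]$ of any $f\in\mathcal{V}$ has trace $\langle f,\xi\rangle/\langle 1,\xi\rangle$.
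\end{lemma}

\proof Partition the given elements $w$ according to their images in $G$. A vector of $\mathcal{V}$ lies in $J$ exactly when its coefficients sum to zero on each part. So $\xi$ is the average of the $u_w$ over the part containing $1$. The stated ratio is the sum of the coefficients of $f$ on that part, which is the trace of its image. \qed

\medskip

It remains to find subspaces of this kind that correspond under $\Theta$. Fix an integer $r$ and finite sets $\Omega\subset\Gamma$ and $K_0\subset K$, each containing $1$. For a finite set $\Phi$ of basis vectors, let $\mathcal{V}(\Phi)$ be the span of the products
\[ f_0\,(u_{\gamma_1}k_1u_{\gamma_1}^*)\,f_1\cdots(u_{\gamma_r}k_ru_{\gamma_r}^*)\,f_r\,u_\gamma, \]
where $f_j\in\Pa_\Phi$, $k_j\in K_0$ and $\gamma,\gamma_j\in\Omega$. It is spanned by finitely many $u_w$, $w\in G_0$.

Any given element of $Q\otimes\C[G_0',c']$ lies in some $Q\otimes\mathcal{V}'(\Phi)$. Enlarge $\Phi$ so that $\kappa(\gamma)\in\Pa_{s\Phi\cup F}$ for all $\gamma\in\Omega$. Now $Q$ commutes with the image of $\theta$, and $Q\,\theta(\Pa'_\Phi)$ spans $\Pa_{s\Phi\cup F}$. The unitaries $\kappa(\gamma)$ and their inverses can be absorbed into the factors $f_j$. Therefore
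\[ \Theta(Q\otimes\mathcal{V}'(\Phi))=\mathcal{V}(s\Phi\cup F). \]
Lemma 3 applies on both sides, since $Q$ is a twisted group algebra of $\F_p^{2d}$. The isometry $\Theta$ matches the subspaces, the ideals and the units, so it matches the two vectors $\xi$. The traces of the quotients therefore agree. \qed

\section{Property (T)}

The argument of this section adapts the codistance method of Ershov and Jaikin-Zapirain \cite{EJ}. The group $H$ plays the part of the local code in an expander code \cite{SS}. Put
\[ \varepsilon=(N^{-1/2}+10/N)^{1/5}. \]

\begin{lemma}
In a unitary representation of $H$ with no nonzero invariant vector, the projections $E_i$ onto the fixed spaces of the $h_i$ satisfy
\[ \Big\|\frac1{|I|}\sum_{i\in I}E_i\Big\|\leq\varepsilon. \]
\end{lemma}

\proof We may assume that the representation is irreducible, so that commutators act as scalars. If $h_i$ and $h_j$ do not commute in it, then the nontrivial powers of $h_j$ carry the fixed space of $h_i$ to other eigenspaces. In that case $E_iE_jE_i=E_i/\ell$, and $\|E_iE_j\|\leq\ell^{-1/2}$.

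Consider a product of five of the $E_i$ with distinct indices. If the five $h_i$ commute in the representation, the product projects onto the $H$-invariant vectors and is zero. Otherwise choose a noncommuting pair as close together as possible in the product. The factors between them commute with both, so the product has norm at most $\ell^{-1/2}$.

The proportion of quintuples with a repeated index is at most $10/|I|$. Hence the fifth power of the average, which is a positive operator, has norm at most $\varepsilon^5$. \qed

\begin{theorem}
If $N$ is large enough in terms of $d$, then $G$ and $G'$ have property (T).
\end{theorem}

\proof A basis vector of $B$ generates the module $C$, and its coordinate functional generates the span of all the coordinate functionals. So $\Lambda$ is a quotient of the Kazhdan group $(R^d\oplus R^d)\rtimes EL_d(R)$, and a fixed finite generating set of that group maps into $\Sigma\cup D$. Hence there is a constant $\rho$, depending only on $d$, such that
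\begin{equation}\label{gap}
\|\eta-E_\Lambda\eta\|\leq\rho\max_{\sigma\in\Sigma}\|\sigma\eta-\eta\|
\end{equation}
for every $D$-invariant vector $\eta$ in a unitary representation of $\Lambda$. Here $E_\Lambda$ is the projection onto the $\Lambda$-invariant vectors.

Take a unitary representation of $G$. Let $E^\pm$ and $E_i^\pm$ be the projections onto the vectors fixed by $H^\pm$ and by $h_i^\pm$. For a $\Lambda$-invariant vector $\xi$, put
\[ \alpha=\xi-E^+\xi,\qquad\beta=\xi-E^-\xi,\qquad \nu(\xi)^2=\|\alpha\|^2+\|\beta\|^2. \]
Both $\alpha$ and $\beta$ are $D$-invariant. The vector $\alpha-g_i\beta=g_iE^-\xi-E^+\xi$ is fixed by $h_i^+$, so it equals $E_i^+\alpha-g_iE_i^-\beta$. By Lemma 4,
\[ \frac1{|I|}\sum_i\|\alpha-g_i\beta\|^2\leq2\varepsilon\,\nu(\xi)^2. \]
Thus for some $k$ the number $\mu=\max_\sigma\|\alpha-g_{(k,\sigma)}\beta\|$ satisfies $\mu^2\leq2|\Sigma|\varepsilon\,\nu(\xi)^2$.

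The vector $\eta=m(\bar a_k)^{-1}\beta$ is $D$-invariant, and
\[ \|\sigma\eta-\eta\|=\|g_{(k,\sigma)}\beta-g_{(k,1)}\beta\|\leq2\mu. \]
Put $\omega=E_\Lambda\beta=E_\Lambda\eta$. By (\ref{gap}), $\|\beta-\omega\|\leq2\rho\mu$, and so $\|\alpha-\omega\|\leq(2\rho+1)\mu$. It follows that
\begin{eqnarray*}
\nu(\xi-\omega)^2&=&\|(1-E^+)(\alpha-\omega)\|^2+\|(1-E^-)(\beta-\omega)\|^2\\
&\leq&4(2\rho+1)^2|\Sigma|\,\varepsilon\,\nu(\xi)^2.
\end{eqnarray*}

Since $|\Sigma|\leq3d^2$, we can fix $N$, depending only on $d$, so that the last coefficient is at most $1/4$. Replacing $\xi$ by $\xi-\omega$ then at least halves $\nu$, and it moves $\xi$ by at most $\nu(\xi)$. Iterating, we reach a $G$-invariant vector within $2\nu(\xi)$ of $\xi$.

Suppose the representation has almost invariant vectors. Since $\Lambda$ has property (T) and $H$ is finite, there is a $\Lambda$-invariant unit vector with $\nu(\xi)<1/2$. The $G$-invariant vector obtained from it is nonzero. \qed

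\section{Hyperbolic Groups}

We now construct a complex on which $G$ acts. The three lemmas of this section hold in both the finite and the infinite case.

Let $\mathcal{G}$ be the following bipartite graph. One side consists of two copies $V^+$ and $V^-$ of $\Lambda/D$. The other side $Y$ is the disjoint union of the sets $Y_i=\Lambda/S_i$. For each $i$, join $\lambda D\in V^+$ to $\lambda S_i\in Y_i$, and join $\lambda D\in V^-$ to $\lambda g_i^{-1}S_i\in Y_i$. Each vertex of $V^\pm$ has exactly one neighbor in each $Y_i$, and each vertex of $Y$ has neighbors in both $V^+$ and $V^-$. Since $D$ and the $S_i$ lie in $P$, each vertex has an image in $\Gamma=\Lambda/P$.

Let $\mathcal{H}$ be the bipartite graph that joins each $h\in H$ to the cosets $h\langle h_i\rangle$, $i\in I$.

\begin{lemma}
The girth of $\mathcal{G}$ is at least $8$, and the girth of $\mathcal{H}$ is at least $12$.
\end{lemma}

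\proof Consider a cycle in $\mathcal{G}$ of length $2r$, with $r=2$ or $3$. Any two of its vertices in $Y$ have a common neighbor, so their indices $i_1,\dots,i_r$ are distinct.

\medskip

{\em Case 1.} The other vertices all have the same sign.

If the sign is $+$, going around the cycle gives $s_1+\cdots+s_r\in D$ with $s_j\in S_{i_j}\setminus D$. This contradicts Lemma 1. For the sign $-$, use the subgroups $g_i^{-1}S_ig_i$ instead.

\medskip

{\em Case 2.} Both signs occur.

Two vertices of the same sign with a common neighbor have the same image in $\Gamma$. If vertices of $V^+$ and $V^-$ have a common neighbor in $Y_i$, their images are $\gamma$ and $\gamma g_i$ for some $\gamma$. The cycle changes sign exactly twice, at distinct indices $i$ and $j$. This gives $g_i=g_j$, a contradiction.

\medskip

A cycle of length $2r$ in $\mathcal{H}$ gives a relation $h_{i_1}^{n_1}\cdots h_{i_r}^{n_r}=1$, with exponents nonzero modulo $\ell$ and cyclically consecutive indices distinct. If $r\leq5$, the independence of the $v_i$ forces each index present to occur at least twice. Then $r=4$, and the word is a commutator $[h_i^a,h_j^b]$, which is nontrivial in $H$. \qed

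\medskip

Form the cone over $\mathcal{G}$, with apex $o$. Attach the trivial group to $o$, a cyclic group $\langle h_y\rangle$ of order $\ell$ to each $y\in Y$, and a copy of $H$ to each $v\in V^\pm$. When $y\in Y_i$ is adjacent to $v$, send $h_y$ to $h_i$ in that copy. This is a simple complex of groups; call its direct limit $U$. The group $\Lambda$ acts on it by permuting the vertices, and comparing presentations gives
\[ G=U\rtimes\Lambda. \]

Make each triangle $(o,y,v)$ hyperbolic, with angles $\pi/4$, $\pi/2$, $\pi/6$ in that order. We use the following result \cite[II.5.6 and II.12.28]{BH}. Suppose that a simple complex of groups lies over a simply connected piecewise hyperbolic $2$-complex with finitely many shapes, and that every injective loop in a vertex link of its local developments has length at least $2\pi$. Then the local groups embed in the direct limit, and the development is CAT$(-1)$.

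Here the links at $o$, $y$ and $v$ are $\mathcal{G}$, a complete bipartite graph, and $\mathcal{H}$. By Lemma 5 the hypothesis holds. So $G$ acts on a CAT$(-1)$ complex $\mathcal{X}$, which contains the cone as a strict fundamental domain for $U$. The stabilizer of $o$ is $\Lambda$. We call the translates of $o$ {\em cone points}.

\begin{lemma}
Let $y_1,\dots,y_r\in Y$, $r\geq2$, with cyclically consecutive terms at distance at least $4$ in $\mathcal{G}$. Then $u=h_{y_1}\cdots h_{y_r}$ is loxodromic, and its axis passes successively through
\[ y_r,\ o,\ y_1,\ h_{y_1}o,\ h_{y_1}y_2,\ h_{y_1}h_{y_2}o,\ \dots,\ uo. \]
An element of $G$ that fixes $o$ and $uo$ fixes every $y_j$.
\end{lemma}

\proof Extend the displayed path periodically by $u$. At a translate of $y_j$, its two directions are at distance $\pi$ in the link. At a cone point they are at distance at least $4\cdot\pi/4$. So the path is a local geodesic, and hence a geodesic.

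An element that fixes $o$ and $uo$ lies in $\Lambda$ and fixes the segment between them. It fixes $y_1$, so it commutes with $h_{y_1}$. Since it fixes $h_{y_1}y_2$, it then fixes $y_2$, and so on. \qed

\begin{lemma}
The group $G$ is infinite and icc.
\end{lemma}

\proof Let $y\in Y$. Take two paths of length $4$ from $y$ in $\mathcal{G}$ that do not backtrack and differ only in the last edge. By Lemma 5, they end at distinct vertices $y_1,y_2$ at distance $4$ from $y$. By Lemma 6, the elements $h_yh_{y_1}$ and $h_yh_{y_2}$ are loxodromic, so $G$ is infinite. Their axes meet in an interval that contains $y$ and has $o$ as an endpoint.

An element $f$ with finite conjugacy class commutes with positive powers of both elements. It therefore translates each axis along itself and preserves this interval, so it fixes $o$ and $y$. As $y$ was arbitrary and $S_i=D$ for some $i$, the element $f$ lies in every $\Lambda$-conjugate of $D$. By Lemma 1, $f=1$. \qed

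\begin{theorem}
For every sufficiently large prime $p$, there are infinite icc hyperbolic groups $G$ and $G'$ with property (T), and cocycles $c$ and $c'$ with values in the $p$-th roots of unity, such that
\[ L(G,c)\cong L(G',c')^{p^6}. \]
\end{theorem}

\proof Take the finite case with $d=6$. Then $\Lambda$ and $\mathcal{G}$ are finite, so $G$ acts properly and cocompactly on $\mathcal{X}$ and is hyperbolic. The same holds for $G'$. The remaining claims are Theorem 1, Theorem 2 and Lemma 7. \qed

\section{Acylindrically Hyperbolic Groups}

In the infinite case $(G',c')=(G,c)$, so Theorem 1 gives an element of the fundamental group. The action on $\mathcal{X}$ is no longer proper. In place of properness we use large angles at cone points, in the manner of Martin \cite{Mar}.

\begin{theorem}
For every prime $p$ and every $d\geq6$, there is an icc acylindrically hyperbolic group $G$ with property (T), and a cocycle $c$ with values in the $p$-th roots of unity, such that
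\[ p^d\in\mathcal{F}(L(G,c)). \]
\end{theorem}

\proof Take the infinite case. By Theorem 1, Theorem 2 and Lemma 7, it suffices to find a WPD element.

By Lemma 1, there are $\gamma_1,\dots,\gamma_r\in\Gamma$ with $\bigcap_j\gamma_jD\gamma_j^{-1}=1$. Fix $i$ with $S_i=D$. For each unit $a$, the vertex $\gamma_jm(a)D\in Y_i$ has stabilizer $\gamma_jD\gamma_j^{-1}$ in $\Lambda$. As $a$ varies, these vertices have infinitely many images in $\Gamma$, whereas a ball in $\mathcal{G}$ has finite image. So we can choose $y_1,\dots,y_r$ at mutual distances at least $6$ whose stabilizers in $\Lambda$ intersect trivially.

Let $u$ be as in Lemma 6. Only the identity fixes both $o$ and $uo$. At each cone point of the axis, the two directions of the axis are at distance at least $3\pi/2$ in the link.

A small ball about a cone point is isometric to a ball in the hyperbolic cone over its link \cite[I.7.16]{BH}. Take a point of the axis in this ball on each side of the cone point. If a geodesic passes close enough to both, it contains two points of the ball whose directions are more than $\pi$ apart in the link. It must then pass through the cone point. By periodicity, the closeness required is uniform along the axis.

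Fix $r_0>0$, and suppose that $f\in G$ moves both endpoints of the segment $[o,u^{2n+1}o]$ by at most $r_0$. In a CAT$(-1)$ space, long segments with endpoints within $r_0$ of each other are arbitrarily close near their middles. So, for $n$ large in terms of $r_0$, the image of the segment under $f$ contains $u^no$ and $u^{n+1}o$.

Thus $f^{-1}u^no$ and $f^{-1}u^{n+1}o$ are among the finitely many cone points of the segment. These two points determine $f$, because the pair $(u^no,u^{n+1}o)$ has trivial stabilizer. Hence $u$ is WPD. \qed

\medskip

For $p=2$ and $d=6$, this is the example with a twist by signs mentioned in the introduction. Several rescalings can also be realized on one group.

\begin{corr}
Every finitely generated subgroup of $\mathbb{Q}_{>0}$ is contained in $\mathcal{F}(L(G,c))$ for some icc acylindrically hyperbolic group $G$ with property (T) and some cocycle $c$ with values in a finite group of roots of unity.
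\end{corr}

\proof Let $n$ run over the pairs $(p,d)$, where $d\in\{6,7\}$ and $p$ ranges over a nonempty finite set of primes that includes those occurring in the subgroup. Take the data of the infinite case for each pair. Let $\Lambda$, $\Gamma$, $P$, $D$ and $c$ be the products of the $\Lambda_n$, $\Gamma_n$, $P_n$, $D_n$ and $c_n$. Let $\Sigma$ be the union of the $\Sigma_n$. Use powers of $t$ as units, and let $m(a)$ act in all the factors at once. Put $S_{(k,\sigma)}=D+m(a_k)T_n$ if $\sigma$ is the generator $\sigma_0$ of the factor $n$, and $S_{(k,\sigma)}=D$ otherwise. Define $G$ as before.

By Lemma 1 in each factor, any three of the $S_i$ are independent modulo $D$, as are any three of the $g_i^{-1}S_ig_i$, and finitely many conjugates of $D$ intersect trivially. The group $\Lambda$ has property (T) and is generated by $\Sigma$ and a finite subset of $D$, so (\ref{gap}) holds for some $\rho$. For large $N$, the proofs above then show that $G$ is icc, acylindrically hyperbolic and Kazhdan.

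Fix $n=(p,d)$. Let $\theta$ be the map of Lemma 2 on that factor and the identity on the others. The resulting $\Theta$ maps $Q\otimes\C[D]$ onto $\C[D]$ and each $Q\otimes\C[S_i]$ onto $\C[S_i]$, and $\kappa(g_i)\in\C[S_i]$. The proof of Theorem 1 applies, with $s$ equal to the identity on the other factors, and gives $p^d\in\mathcal{F}(L(G,c))$. Since the fundamental group contains both $p^6$ and $p^7$, it contains $p$. \qed

\end{document}
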